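\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\title[The sharp Littlewood conjecture for sets]{The sharp Littlewood conjecture for sets of integers in $L^p$, $0<p\leq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{42A05, 11R06, 42A38, 47A68}

\begin{document}

\begin{abstract}
We show that, among all sets of $N$ integers, arithmetic progressions minimize the $L^p$ norm of the exponential sum for $0<p<2$ and maximize it for $2<p\leq 4$. This holds for every $N$, and every other set misses the extremal value by an explicit amount. On the real line, intervals are the only extremizers for $1<p\leq 4$, $p\neq 2$, which solves a problem of Christ in dimension one for $2<p<4$. Both results come from a sharp lower bound for the Mahler measure of a weighted sum of squares of integer polynomials.
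\end{abstract}

\maketitle

\section{Introduction}
To a set $A\subset\Z$ with $N\geq 1$ elements we attach the exponential sum
$$
f_A(z)=\sum_{n\in A}z^n \, ,
$$
regarded as a function on the unit circle $\T$. Let $m$ be the normalized Lebesgue measure on $\T$, and write $\|f\|_p^p=\int_\T|f|^p\,dm$ for $p>0$. If $A$ is an arithmetic progression, then $|f_A|$ has the same distribution as the modulus of the Dirichlet kernel
$$
D_N(z)=1+z+\dots+z^{N-1}\, .
$$
We put $D_0=0$, and we count sets with one or two elements as progressions.

By Parseval's identity, $\|f_A\|_2=\|D_N\|_2$. The sharp Littlewood conjecture for sets predicts that progressions are extremal on both sides of this exponent:
\begin{align}
\|f_A\|_p&\geq\|D_N\|_p \quad\text{for } 0<p<2\, , \label{below two}\\
\|f_A\|_p&\leq\|D_N\|_p \quad\text{for } p>2\, . \label{above two}
\end{align}
The question originates with Hardy and Littlewood \cite{HL48}. The conjecture for the whole range of $p$ is stated by Kleme\v{s} \cite{Kle01}, who also allows unimodular coefficients.

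For even integers $p$, inequality \eqref{above two} is a case of Gabriel's rearrangement theorem \cite{Gab32}. The exponent $p=1$ has received the most attention. Konyagin \cite{Kon81} and McGehee, Pigno and Smith \cite{MPS81} proved $\|f_A\|_1\geq c\log N$, and we refer to \cite{BG26} for the history of the constant. Very recently, Alsalem proved \eqref{below two} for $p=1$, first for large $N$ through an inverse theorem \cite{Als26a}, and then for all $N$ by a computer-assisted argument \cite{Als26b}. More is known when the frequencies are consecutive and only the coefficients vary. Kleme\v{s} \cite{Kle01} treated coefficients $\pm1$ for $0<p\leq 4$, and complex coefficients of modulus at least one are treated for $p=1$ in \cite{WL26}.

Our main result settles the conjecture for arbitrary sets and all exponents up to $4$.

\begin{theorem}\label{thm sets}
Let $A$ be a set of $N\geq 1$ integers. Then \eqref{below two} holds for $0<p<2$, and \eqref{above two} holds for $2<p\leq 4$. For each of these $p$, equality occurs if and only if $A$ is an arithmetic progression.
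\end{theorem}

Differentiating at $p=2$ gives in addition
$$
\int_\T|f_A|^2\log|f_A|^2\,dm\leq\int_\T|D_N|^2\log|D_N|^2\,dm\, ,
$$
so progressions also minimize the entropy of the probability density $|f_A|^2/N$.

Kleme\v{s} \cite{Kle01} observed that the whole range $0<p\leq4$ would follow from a comparison of the integrals of $\log(s+|f|^2)$, $s>0$. The same integrals are central in \cite{Als26a,Als26b}. We prove this comparison for every $s$, and in a more general form.

\begin{theorem}\label{thm mahler}
Let $f_1,\dots,f_K\in\Z[z,z^{-1}]$ and $t_1,\dots,t_K>0$. Put $N_j=|f_j(1)|$ and assume that not all $N_j$ vanish. Then
\begin{equation}\label{mahler inequality}
\int_\T\log\Big(\sum_{j=1}^K t_j|f_j|^2\Big)\,dm\geq\int_\T\log\Big(\sum_{j=1}^K t_j|D_{N_j}|^2\Big)\,dm\, .
\end{equation}
\end{theorem}

An inequality of this shape was proved in \cite[Theorem 1.1]{Kle09} for polynomials $f_j$ with $N_j$ consecutive coefficients equal to $\pm1$. That proof compares the minors of two Toeplitz matrices one by one. As noted in \cite[\S 3.2]{Kle09}, the termwise comparison fails once gaps are allowed, even for coefficients $0$ and $1$, and it is asked there whether the inequalities survive. Theorem \ref{thm mahler} shows that the logarithmic inequality does survive for such coefficients.

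We do not compare minors. Instead, we run a stationary version of Gaussian elimination, in the form of the star-mesh transformation of electrical networks, on measures on the set of integer polynomials. Testing the resulting equation against the linear function $r\mapsto r(\zeta)$ relates it to the left side of \eqref{mahler inequality}. Testing the same equation against the nonlinear function $r\mapsto 1-\zeta^{r(1)}$ relates it to the right side. When all $f_j$ are Dirichlet kernels, the construction reduces to the classical Wiener--Hopf factorization of a random walk by its ladder heights \cite[Chapters XII and XVIII]{Fel71}.

The argument also gives an explicit lower bound for the loss in \eqref{mahler inequality}, which leads to a gap independent of $N$.

\begin{proposition}\label{prop gap}
Let $A$ be a set of $N$ integers which is not an arithmetic progression. Then, for all $s>0$,
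\begin{equation}\label{log gap}
\int_\T\log\frac{s+|f_A|^2}{s+|D_N|^2}\,dm\geq\frac{s^2}{9(1+s)^4}\, ,
\end{equation}
and, for all $0<p\leq4$,
\begin{equation}\label{p gap}
\Big|\,\|f_A\|_p^p-\|D_N\|_p^p\,\Big|\geq\frac{p^2\,|4-p^2|}{864}\, .
\end{equation}
\end{proposition}

At $p=1$ we obtain $\|f_A\|_1\geq\|D_N\|_1+1/288$, with no machine computation. The gap in \cite[Theorem 3.1]{Als26b} is $1/32000$.

Finally, we turn to the real line. For a measurable set $E\subset\R$ of finite measure $|E|$, let
$$
\widehat{\one_E}(\xi)=\int_E e^{-2\pi i x\xi}\,dx\, .
$$
Christ \cite{Chr15} asked which subsets of $\R^d$ of given measure maximize $\|\widehat{\one_E}\|_{L^p}$ for $p>2$. He proved that maximizers exist, and that they are ellipsoids when $p$ is sufficiently close to one of $4,6,8,\dots$. In dimension one we answer the question for all $2<p<4$, together with its counterpart below $2$.

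\begin{theorem}\label{thm line}
Let $E\subset\R$ be measurable with $0<|E|<\infty$, and let $I$ be an interval with $|I|=|E|$. Then
\begin{align*}
\|\widehat{\one_E}\|_{L^p(\R)}&\geq\|\widehat{\one_I}\|_{L^p(\R)}\quad\text{for }1<p<2\, ,\\
\|\widehat{\one_E}\|_{L^p(\R)}&\leq\|\widehat{\one_I}\|_{L^p(\R)}\quad\text{for }2<p\leq4\, .
\end{align*}
For each of these $p$, equality occurs if and only if $E$ is an interval up to a null set.
\end{theorem}

Two parts of the conjecture in \cite{Kle01} are not treated here. The logarithmic integrals give no sign information for $p>4$, and our proof uses integrality, so it does not cover general unimodular coefficients.

Section \ref{sec prelim} collects the standard facts we need. Theorems \ref{thm sets} and \ref{thm mahler} and Proposition \ref{prop gap} are proved in Section \ref{sec main}, and Theorem \ref{thm line} in Section \ref{sec line}.

\section{Preliminaries on logarithmic integrals}\label{sec prelim}
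The Mahler measure of a bounded measurable function $Q\geq0$ on $\T$ is
$$
M(Q)=\exp\int_\T\log Q\,dm\, .
$$
It is multiplicative and monotone in $Q$, and $M(Q)\leq\int_\T Q\,dm$. It is positive if $Q$ is a nonzero trigonometric polynomial. By Jensen's formula, for every $q\in\C[z]$,
\begin{equation}\label{jensen}
M(|q|^2)\geq|q(0)|^2\, ,\qquad\text{and}\qquad M(|1-z|^2)=1\, .
\end{equation}

The series in the first lemma is familiar from the fluctuation theory of random walks, see \cite[Chapter XVIII]{Fel71}. We write $H^{*n}$ for the $n$-fold convolution of $H$.

\begin{lemma}\label{lem walk}
Let $H:\Z\to[0,\infty)$ satisfy $\sum_k H(k)\leq1$, and put $\varphi(\zeta)=\sum_k H(k)\zeta^k$ for $\zeta\in\T$. Then
$$
\int_\T\log|1-\varphi|^2\,dm\leq-2\sum_{n=1}^\infty\frac{H^{*n}(0)}{n}\, ,
$$
where both sides are allowed to be $-\infty$.
\end{lemma}

\begin{proof}
Let $0<\rho<1$. Since $|\varphi|\leq1$,
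$$
|1-\rho\varphi|^2-\rho|1-\varphi|^2=(1-\rho)(1-\rho|\varphi|^2)\geq0\, .
$$
The series $\log|1-\rho\varphi|^2=-2\Re\sum_{n\geq1}\rho^n\varphi^n/n$ converges uniformly, and $\int_\T\varphi^n\,dm=H^{*n}(0)\geq 0$. Therefore,
$$
\int_\T\log|1-\varphi|^2\,dm\leq-\log\rho-2\sum_{n=1}^\infty\frac{\rho^nH^{*n}(0)}{n}\, .
$$
Let $\rho\to1$ and use monotone convergence.
\end{proof}

The second lemma contains the classical formulas by which Kleme\v{s} \cite{Kle01} passes from logarithms to powers. Put
$$
c_\alpha=\frac{\alpha\sin\pi\alpha}{\pi}\, ,
$$
so that $c_\alpha>0$ for $0<\alpha<1$ and $c_\alpha<0$ for $1<\alpha<2$.

\begin{lemma}\label{lem powers}
For $y\geq0$,
\begin{align}
y^\alpha&=c_\alpha\int_0^\infty\log\Big(1+\frac ys\Big)s^{\alpha-1}\,ds\, , && 0<\alpha<1\, ,\label{power one}\\
y^\alpha&=c_\alpha\int_0^\infty\Big(\log\Big(1+\frac ys\Big)-\frac ys\Big)s^{\alpha-1}\,ds\, , && 1<\alpha<2\, .\label{power two}
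\end{align}
Each integrand has constant sign.
\end{lemma}

\begin{proof}
By scaling, we may take $y=1$. After an integration by parts, the two integrals become
$$
\frac1\alpha\int_0^\infty\frac{s^{\alpha-1}}{1+s}\,ds\qquad\text{and}\qquad-\frac1\alpha\int_0^\infty\frac{s^{\alpha-2}}{1+s}\,ds\, .
$$
By Euler's reflection formula, each equals $\pi/(\alpha\sin\pi\alpha)$ in its range of $\alpha$. The last claim follows from $0\leq\log(1+u)\leq u$ for $u\geq 0$.
\end{proof}

\section{Proof of Theorems \ref{thm sets} and \ref{thm mahler}}\label{sec main}

\subsection{The reduction to logarithms}
We first deduce Theorem \ref{thm sets} from Theorem \ref{thm mahler} and Proposition \ref{prop gap}. For a set $A$ of $N$ integers and $s>0$, let
\begin{equation}\label{def delta}
\delta(s)=\int_\T\log\frac{s+|f_A|^2}{s+|D_N|^2}\,dm\, .
\end{equation}
Theorem \ref{thm mahler} with $(f_1,t_1)=(1,s)$ and $(f_2,t_2)=(f_A,1)$ gives $\delta(s)\geq0$.

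Let $0<p<4$, $p\neq2$, and $\alpha=p/2$. Apply Lemma \ref{lem powers} to $y=|f_A|^2$ and to $y=|D_N|^2$, integrate over $\T$ using Tonelli's theorem, and subtract. The linear terms in \eqref{power two} cancel because $\|f_A\|_2=\|D_N\|_2$. In both ranges of $\alpha$ we get
\begin{equation}\label{difference of norms}
\|f_A\|_p^p-\|D_N\|_p^p=c_\alpha\int_0^\infty\delta(s)s^{\alpha-1}\,ds\, .
\end{equation}
The sign of $c_\alpha$ now gives \eqref{below two} and \eqref{above two}, and $p=4$ follows by continuity. Progressions give equality, and \eqref{p gap} shows that no other set does.

\subsection{Notation and the star-mesh identity}\label{subsec notation}
Let
$$
\cP=\{r\in\Z[z]\,:\,r(0)\geq1\}\, .
$$
Every nonzero $f\in\Z[z,z^{-1}]$ can be written in exactly one way as $\pm z^n r$ with $n\in\Z$ and $r\in\cP$. We denote this $r$ by $[f]$. Thus
\begin{equation}\label{bracket}
|[f]|=|f|\ \text{ on }\T\, ,\qquad\text{and}\qquad[f](1)=\pm f(1)\, .
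\end{equation}

Let $f_j$ and $t_j$ be as in Theorem \ref{thm mahler}. We discard the $f_j$ that are identically zero, and by \eqref{bracket} we may assume that the others belong to $\cP$. For $\zeta\in\T$ put
$$
Q(\zeta)=\sum_j t_j|f_j(\zeta)|^2\, ,\qquad L(\zeta)=\sum_j t_j\,|1-\zeta^{f_j(1)}|^2\, .
$$
Both are nonzero trigonometric polynomials. Since
$$
L(\zeta)=|1-\zeta|^2\sum_j t_j|D_{N_j}(\zeta)|^2\, ,
$$
it follows from \eqref{jensen} that the right side of \eqref{mahler inequality} equals $\log M(L)$. So our task is to prove $M(Q)\geq M(L)$.

A measure on the countable set $\cP$ will mean a function $\nu:\cP\to[0,\infty)$ with finite mass $\|\nu\|=\sum_r\nu(r)$. Let $e_r$ be the unit mass at $r$, and let
$$
\mu=\sum_j t_j\,e_{f_j}\, .
$$
For $W>0$ we define a map on measures by
\begin{equation}\label{def T}
T_W\nu=\mu+\frac1{2W}\sum_{r\neq r'}\nu(r)\nu(r')\,e_{[r-r']}\, ,
\end{equation}
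where the sum runs over ordered pairs of distinct elements of $\cP$. This map is monotone: $\nu\leq\nu'$ implies $T_W\nu\leq T_W\nu'$. It sends finitely supported measures to finitely supported measures.

Call a function $g:\cP\to\C$ admissible if
$$
|g([r-r'])|=|g(r)-g(r')|\quad\text{for all distinct }r,r'\in\cP\, .
$$
For each $\zeta\in\T$, the two functions
\begin{equation}\label{two functions}
g(r)=r(\zeta)\qquad\text{and}\qquad g(r)=1-\zeta^{r(1)}
\end{equation}
are admissible. For the first this is \eqref{bracket}. For the second we combine \eqref{bracket} with the identity $|1-\zeta^{\pm(k-k')}|=|\zeta^k-\zeta^{k'}|$ for integers $k,k'$. The integral $\int|g|^2\,d\mu$ equals $Q(\zeta)$ in the first case and $L(\zeta)$ in the second.

\begin{lemma}\label{lem star mesh}
Let $\nu$ be a measure on $\cP$, and let $g$ be admissible and bounded on the support of $\nu$. Then
\begin{equation}\label{star mesh}
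\int|g|^2\,d(T_W\nu)=\int|g|^2\,d\mu+\frac{\|\nu\|}{W}\int|g|^2\,d\nu-\frac1W\Big|\int g\,d\nu\Big|^2\, .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{def T} and admissibility,
$$
\int|g|^2\,d(T_W\nu)=\int|g|^2\,d\mu+\frac1{2W}\sum_{r,r'}\nu(r)\nu(r')\,|g(r)-g(r')|^2\, .
$$
Here we have included the terms with $r=r'$, since they vanish. Expanding the square gives \eqref{star mesh}.
\end{proof}

\subsection{The main part}
We use the first function in \eqref{two functions} to produce a fixed point of $T_W$ at $W=M(Q)$. We then use the second function to show that such a fixed point can only exist if $W\geq M(L)$.

\begin{lemma}\label{lem fixed point}
Let $W=M(Q)$. There is a measure $\nu$ on $\cP$ with $T_W\nu=\nu$ and $\|\nu\|\leq W$.
\end{lemma}

\begin{proof}
For the moment let $W>0$ be arbitrary, and define
$$
\nu_0=0\, ,\qquad\nu_{n+1}=T_W\nu_n\, .
$$
These measures are finitely supported, and they increase with $n$ because $T_W$ is monotone.

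Suppose that the mass of some iterate exceeds $W$. Choose $n$ with $\|\nu_n\|\leq W<\|\nu_{n+1}\|$, and let $\sigma$ be the convex combination of $\nu_n$ and $\nu_{n+1}$ that has mass $W$. Since $\nu_n\leq\sigma\leq\nu_{n+1}$,
$$
\sigma\leq\nu_{n+1}=T_W\nu_n\leq T_W\sigma\, .
$$
Consider the polynomial $q=\sum_r\sigma(r)\,r$. For $\zeta\in\T$, Lemma \ref{lem star mesh} with $g(r)=r(\zeta)$ gives
$$
\int|r(\zeta)|^2\,d\sigma\leq\int|r(\zeta)|^2\,d(T_W\sigma)=Q(\zeta)+\int|r(\zeta)|^2\,d\sigma-\frac{|q(\zeta)|^2}{W}\, .
$$
All the sums are finite, so we may cancel and obtain $Q\geq|q|^2/W$ on $\T$. Every $r\in\cP$ has $r(0)\geq1$, and hence $q(0)\geq\|\sigma\|=W$. By \eqref{jensen},
$$
M(Q)\geq\frac{q(0)^2}{W}\geq W\, .
$$

We have shown that if $W>M(Q)$, then $\|\nu_n\|\leq W$ for all $n$. For fixed $n$, the mass $\|\nu_n\|$ is a polynomial in $1/W$. By continuity, the same bound therefore holds for $W=M(Q)$. For this $W$, the iterates increase to a measure $\nu$ with $\|\nu\|\leq W$, and monotone convergence in \eqref{def T} gives $T_W\nu=\nu$.
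\end{proof}

\begin{lemma}\label{lem factorization}
Let $W>0$, and let $\nu$ be a measure on $\cP$ with $T_W\nu=\nu$ and $\|\nu\|\leq W$. Put
\begin{equation}\label{def H}
H(k)=\frac1W\sum_{r\,:\,r(1)=k}\nu(r)\, ,\qquad\varphi(\zeta)=\sum_{k\in\Z}H(k)\zeta^k\, .
\end{equation}
Then, on $\T$,
\begin{equation}\label{factorization}
L=W|1-\varphi|^2-\frac{(W-\|\nu\|)^2}{W}\, .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\zeta\in\T$ and write $w=\|\nu\|$ and $\Phi=W\varphi(\zeta)=\int\zeta^{r(1)}\,d\nu$. The admissible function $g(r)=1-\zeta^{r(1)}$ is bounded, and
$$
\int g\,d\nu=w-\Phi\, ,\qquad\int|g|^2\,d\nu=2w-2\Re\Phi\, .
$$
Since $T_W\nu=\nu$, Lemma \ref{lem star mesh} gives
$$
2w-2\Re\Phi=L(\zeta)+\frac{w(2w-2\Re\Phi)-|w-\Phi|^2}{W}=L(\zeta)+\frac{w^2-|\Phi|^2}{W}\, .
$$
Multiplying by $W$ and rearranging,
$$
W L(\zeta)=2Ww-2W\Re\Phi-w^2+|\Phi|^2=|W-\Phi|^2-(W-w)^2\, ,
$$
which is \eqref{factorization}.
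\end{proof}

Now take $W=M(Q)$ and let $\nu$ be given by Lemma \ref{lem fixed point}. The function $H$ in \eqref{def H} is nonnegative and has sum $\|\nu\|/W\leq1$. By \eqref{factorization} we have $L\leq W|1-\varphi|^2$. Taking logarithms and applying Lemma \ref{lem walk}, we arrive at
\begin{equation}\label{main estimate}
\log M(Q)-\log M(L)\geq2\sum_{n=1}^\infty\frac{H^{*n}(0)}{n}\geq0\, .
\end{equation}
This proves Theorem \ref{thm mahler}. \qed

\subsection{Proof of Proposition \ref{prop gap}}
After a translation, $A=\{0=n_1<n_2<\dots<n_N\}$, where $N\geq3$. We apply the preceding argument to $\mu=s\,e_1+e_{f_A}$. Then $W=M(s+|f_A|^2)$, and the left side of \eqref{main estimate} is the quantity $\delta=\delta(s)$ from \eqref{def delta}. Keeping two terms of the series,
\begin{equation}\label{two terms}
\delta\geq2H(0)+H^{*2}(0)\geq2H(0)+2H(1)H(-1)\, .
\end{equation}
The equation $\nu=T_W\nu$ implies
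\begin{equation}\label{propagation}
\nu(1)\geq s\, ,\qquad\nu(f_A)\geq1\, ,\qquad\nu([r-r'])\geq\frac{\nu(r)\nu(r')}{W}\quad\text{for }r\neq r'\, .
\end{equation}
In the last inequality we counted both ordered pairs $(r,r')$ and $(r',r)$. Let
$$
u=[f_A-1]=\sum_{i=2}^N z^{n_i-n_2}\, ,\qquad v=[f_A-u]\, .
$$
As $f_A(1)-u(1)=1$, the polynomial $v$ is well defined and $v(1)=\pm1$. By \eqref{propagation}, $\nu(u)\geq s/W$ and $\nu(v)\geq s/W^2$.

We claim that $v$ is not the constant $1$. Otherwise $f_A-u=\pm z^n$ for some $n$, and the sign is $+$ by evaluation at $z=1$. Then the $N-1$ numbers $n_i-n_2$, $2\leq i\leq N$, all lie in $A$. They are increasing and smaller than $n_N$, so $n_i-n_2=n_{i-1}$ for every $i\geq 2$. This makes $A$ a progression, contrary to the hypothesis.

If $v(1)=1$, then $[v-1]$ is defined and vanishes at $z=1$, so
$$
H(0)\geq\frac{\nu([v-1])}{W}\geq\frac{\nu(v)\nu(1)}{W^2}\geq\frac{s^2}{W^4}\, .
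$$
If $v(1)=-1$, then
$$
H(1)H(-1)\geq\frac{\nu(1)\nu(v)}{W^2}\geq\frac{s^2}{W^4}\, .
$$
In both cases \eqref{two terms} gives $\delta\geq2s^2/W^4$. Moreover, $W=e^\delta M(L)$ and $M(L)\leq\int_\T L\,dm=2(1+s)$. Hence
$$
\delta e^{4\delta}\geq x\, ,\qquad\text{where}\quad x=\frac{s^2}{8(1+s)^4}\leq\frac1{128}\, .
$$
If $\delta<x$, this yields $\delta\geq xe^{-1/32}\geq8x/9$. So $\delta\geq8x/9$ in all cases, which is \eqref{log gap}.

To prove \eqref{p gap}, let $0<p<4$, $p\neq2$, and $\alpha=p/2$. We have
$$
\int_0^\infty\frac{s^{\alpha+1}}{(1+s)^4}\,ds=\frac{\Gamma(\alpha+2)\Gamma(2-\alpha)}{6}=\frac{\pi\alpha(1-\alpha^2)}{6\sin\pi\alpha}\, .
$$
Inserting \eqref{log gap} in the identity \eqref{difference of norms}, we get
$$
\Big|\,\|f_A\|_p^p-\|D_N\|_p^p\,\Big|\geq\frac{\alpha^2|1-\alpha^2|}{54}=\frac{p^2\,|4-p^2|}{864}\, .
$$
The case $p=2$ is trivial, and $p=4$ follows by continuity. This proves Proposition \ref{prop gap} and completes the proof of Theorem \ref{thm sets}. \qed

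\section{Proof of Theorem \ref{thm line}}\label{sec line}
For a set $E\subset\R$ of finite measure and $s>0$, let
$$
\Lambda_E(s)=\int_\R\log\Big(1+\frac{|\widehat{\one_E}(\xi)|^2}{s}\Big)\,d\xi\, .
$$
By Plancherel's theorem $\Lambda_E(s)\leq|E|/s$, and by dominated convergence $\Lambda_E$ is continuous on $(0,\infty)$. Translations do not change $|\widehat{\one_I}|$, so we take $I=[0,|E|)$.

\begin{lemma}\label{lem line log}
For all $s>0$ we have $\Lambda_E(s)\geq\Lambda_I(s)$.
\end{lemma}

\begin{proof}
Assume first that $E$ is a finite union of bounded intervals with rational endpoints, and let $n$ run through the multiples of a common denominator. Up to a null set,
$$
E=\bigcup_{a\in A_n}\Big[\frac an,\frac{a+1}n\Big)\, ,
$$
where $A_n\subset\Z$ has $n|E|$ elements. Put $\kappa(u)=\pi u/\sin\pi u$, with $\kappa(0)=1$. For $|\xi|\leq n/2$,
$$
\frac1n\,\big|f_{A_n}(e^{-2\pi i\xi/n})\big|=\kappa(\xi/n)\,|\widehat{\one_E}(\xi)|\, ,\qquad1\leq\kappa(\xi/n)\leq\frac\pi2\, .
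$$
By dominated convergence, as $n\to\infty$,
$$
n\int_\T\log\Big(1+\frac{|f_{A_n}|^2}{n^2s}\Big)\,dm=\int_{-n/2}^{n/2}\log\Big(1+\frac{\kappa(\xi/n)^2|\widehat{\one_E}(\xi)|^2}{s}\Big)\,d\xi\longrightarrow\Lambda_E(s)\, .
$$
The same holds for $I$, with $D_{n|E|}$ in place of $f_{A_n}$. Theorem \ref{thm mahler}, applied to the polynomials $1$ and $f_{A_n}$ with weights $n^2s$ and $1$, therefore proves the lemma for such $E$.

For any two sets $E,F$ of finite measure, the Cauchy--Schwarz inequality and Plancherel's theorem give
$$
|\Lambda_E(s)-\Lambda_F(s)|\leq\frac1s\int_\R\Big||\widehat{\one_E}|^2-|\widehat{\one_F}|^2\Big|\,d\xi\leq\frac{|E\triangle F|^{1/2}\,(|E|^{1/2}+|F|^{1/2})}{s}\, .
$$
The general case follows by approximating $E$ in measure by sets of the above type, since the corresponding intervals then converge to $I$.
\end{proof}

For the cases of equality we use the fourth moment. The next lemma is a special case of Riesz's rearrangement inequality and of Burchard's description of its extremizers \cite{Bur96}. We include a direct proof.

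\begin{lemma}\label{lem fourth}
Let $0<|E|<\infty$. Then $\|\widehat{\one_E}\|_{L^4(\R)}^4\leq\frac23|E|^3$, with equality if and only if $E$ is an interval up to a null set.
\end{lemma}

\begin{proof}
Let $\lambda$ be Lebesgue measure restricted to $E$, and let $R(h)=|E\cap(E+h)|$. The function $R$ is even and continuous, and by Plancherel's theorem
$$
\|\widehat{\one_E}\|_{L^4(\R)}^4=\int_\R R(h)^2\,dh=2\iint_{x<y}R(y-x)\,d\lambda(x)\,d\lambda(y)\, .
$$
For $x<y$, the number $R(y-x)$ is the measure of the set of $u$ for which both $x+u$ and $y+u$ lie in $E$. Using only the first condition for $u\leq0$ and only the second for $u>0$, we find
\begin{equation}\label{order bound}
R(y-x)\leq|E|-\lambda([x,y])\, .
\end{equation}
The distribution function of $\lambda$ maps $\lambda$ to Lebesgue measure on $[0,|E|]$. So integrating \eqref{order bound} gives the upper bound $\frac23|E|^3$. If $E$ is an interval, then \eqref{order bound} is an equality for $x,y\in E$, and the bound is attained.

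Conversely, suppose that the bound is attained. By continuity, \eqref{order bound} is then an equality for all $x<y$ in the closed support $S$ of $\lambda$. We have $R(h)<|E|$ for $h\neq0$, because a nonzero integrable function cannot be periodic. Hence $\lambda([x,y])>0$ for all $x<y$ in $S$. Thus $S$ has no gaps and is an interval. For $h>0$ and $x,x+h\in S$, the quantity $\lambda([x,x+h])=|E|-R(h)$ does not depend on $x$. By Lebesgue's differentiation theorem, $\one_E$ is constant almost everywhere on $S$. Therefore $E=S$ up to a null set.
\end{proof}

Lemma \ref{lem fourth} is the case $p=4$ of Theorem \ref{thm line}. Now let $1<p<4$, $p\neq2$, and $\alpha=p/2$. The norm $\|\widehat{\one_I}\|_{L^p(\R)}$ is finite. As in \eqref{difference of norms}, Lemma \ref{lem powers} and the theorems of Tonelli and Plancherel give
\begin{equation}\label{line difference}
\|\widehat{\one_E}\|_{L^p(\R)}^p=\|\widehat{\one_I}\|_{L^p(\R)}^p+c_\alpha\int_0^\infty\big(\Lambda_E(s)-\Lambda_I(s)\big)s^{\alpha-1}\,ds\, ,
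\end{equation}
where both sides may be $+\infty$ if $p<2$. Lemma \ref{lem line log} and the sign of $c_\alpha$ yield the two inequalities of the theorem.

Intervals clearly give equality. Conversely, suppose that equality holds for one such $p$. The integrand in \eqref{line difference} is continuous and nonnegative, so $\Lambda_E(s)=\Lambda_I(s)$ for all $s>0$. Since $0\leq u-\log(1+u)\leq u^2/2$ for $u\geq0$, dominated convergence gives
$$
\|\widehat{\one_E}\|_{L^4(\R)}^4=\lim_{s\to\infty}2s^2\Big(\frac{|E|}{s}-\Lambda_E(s)\Big)\, ,
$$
and the same formula holds for $I$. So the two fourth moments agree, and Lemma \ref{lem fourth} shows that $E$ is an interval up to a null set. \qed

\begin{thebibliography}{MPS81}

\bibitem[Als26a]{Als26a}
A.~E. Alsalem, \emph{A proof of the inverse and strong Littlewood conjectures}, arXiv:2612.03970 (2026).

\bibitem[Als26b]{Als26b}
A.~E. Alsalem, \emph{The strong Littlewood conjecture for every $N$ and a simpler inverse theorem}, arXiv:2612.39753 (2026).

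\bibitem[BG26]{BG26}
T.~F. Bloom and B.~Green, \emph{Remarks on the inverse Littlewood conjecture}, Q. J. Math. \textbf{77} (2026), no.~3, 541--552.

\bibitem[Bur96]{Bur96}
A.~Burchard, \emph{Cases of equality in the Riesz rearrangement inequality}, Ann. of Math. (2) \textbf{143} (1996), 499--527.

\bibitem[Chr15]{Chr15}
M.~Christ, \emph{On an extremization problem concerning Fourier coefficients}, arXiv:1506.00153 (2015).

\bibitem[Fel71]{Fel71}
W.~Feller, \emph{An introduction to probability theory and its applications, Vol.~II}, 2nd ed., Wiley, New York, 1971.

\bibitem[Gab32]{Gab32}
R.~M. Gabriel, \emph{The rearrangement of positive Fourier coefficients}, Proc. London Math. Soc. (2) \textbf{33} (1932), 32--51.

\bibitem[HL48]{HL48}
G.~H. Hardy and J.~E. Littlewood, \emph{A new proof of a theorem on rearrangements}, J. London Math. Soc. \textbf{23} (1948), 163--168.

\bibitem[Kle01]{Kle01}
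I.~Kleme\v{s}, \emph{Finite Toeplitz matrices and sharp Littlewood conjectures}, Algebra i Analiz \textbf{13} (2001), no.~1, 39--59.

\bibitem[Kle09]{Kle09}
I.~Kleme\v{s}, \emph{Polarization of an inequality}, arXiv:0905.1426 (2009).

\bibitem[Kon81]{Kon81}
S.~V. Konyagin, \emph{On the Littlewood problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 243--265.

\bibitem[MPS81]{MPS81}
O.~C. McGehee, L.~Pigno, and B.~Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. (2) \textbf{113} (1981), 613--618.

\bibitem[WL26]{WL26}
\emph{A weighted $L^1$ lower bound for polynomials}, arXiv:2612.11148 (2026).

\end{thebibliography}

\end{document}
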